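\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\sd}{sd}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Kawasaki and Glauber dynamics of attractive systems]{Polynomial equivalence of Kawasaki and Glauber dynamics for attractive spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study attractive systems of $N$ binary spins with bounded local fields, possibly with hard constraints. If the Glauber dynamics has relaxation time at most $\tau$ at every uniform external field, then the Kawasaki dynamics has relaxation time $O(N^3\tau^2\log(N\tau))$ at every particle number. Only the fields near the one selected by the particle number matter, and a converse holds. No decay of correlations is assumed. We deduce that the dynamical thresholds of the two Ising ensembles on bounded-degree graphs correspond exactly. We also obtain polynomial mixing of the Kawasaki dynamics at the tree uniqueness threshold, at the critical point of $\mathbb Z^d$ for $d\ge5$, for the FK--Ising model with a fixed number of edges on every graph, and for uniform integer partitions. The proof uses the external field as a reservoir for the conserved quantity, together with a Poincar\'e inequality for one-forms.
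\end{abstract}

\maketitle

\section*{Introduction}

This article concerns systems of $N$ sites, each of which is empty or occupied. A configuration is the set $x$ of occupied sites, and $S(x)=|x|$ is the number of particles. The law $\mu$ of the system is attractive: occupying one site makes the others more likely to be occupied. The ferromagnetic Ising model is the main example. Precise definitions are in Section~\ref{s_setting}.

There are two ensembles. The grand canonical ensemble (gce) with external field $\lambda\in\R$ and the canonical ensemble (ce) with $k$ particles are
\[
\mu_\lambda(x)=\frac1Z\,e^{\lambda S(x)}\mu(x)\qquad\text{and}\qquad \nu_k(x)=\mu(x\mid S=k).
\]
The gce is sampled by the Glauber dynamics, which updates one site at a time. The ce is sampled by the Kawasaki dynamics, which moves one particle at a time. Much less is known about the second. Conditioning on $S$ destroys attractivity, and with it the monotone couplings and correlation inequalities that are available for the gce.

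Existing results for the ce therefore assume considerably more than fast mixing of the gce. On $\mathbb Z^d$, the spectral gap and the logarithmic Sobolev inequality were obtained under strong spatial mixing by Lu \& Yau~\cite{LY93} and Yau~\cite{Yau96}; see also~\cite{CM00,CMR02}. Kwon \& Menz~\cite{KM} treated unbounded spins with strong interaction in one dimension. On graphs of maximum degree $\Delta$, Kuchukova, Pappik, Perkins \& Yap~\cite{KPPY} proved fast mixing for the Ising model strictly below the tree uniqueness threshold $\beta_u$, as conjectured in~\cite{CDKP}. Above $\beta_u$ they proved fast mixing at large magnetization and slow mixing at small magnetization, and they asked for the threshold in both ensembles. Their upper bounds follow~\cite{JMPV} and rest on a zero-free region and a local central limit theorem. Bauerschmidt, Bodineau \& Dagallier~\cite{BBD} work instead under a spectral smallness condition.

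For the gce, polynomial bounds are now known in several situations where these assumptions fail. Examples are the critical Ising model in high dimensions~\cite{BD}, the Ising model at $\beta_u$ \cite{CCYZ}, and the FK--Ising model on arbitrary graphs~\cite{GJ}. This raises the question of whether \emph{polynomial mixing of the Glauber dynamics alone implies polynomial mixing of the Kawasaki dynamics}. To our knowledge this question was open. We answer it affirmatively for attractive systems (Theorems~\ref{t_main} and~\ref{t_local}), and we prove a converse (Theorem~\ref{t_converse}).

Our approach bears some resemblance to the way Kwon \& Menz~\cite{KM} remove the constraint, building on the two-scale approach~\cite{GOVW}. They let one family of blocks act as a reservoir, so that the remaining spins become unconstrained. They then compare the reservoir with a gce whose field follows the amount that the reservoir has to absorb. Our converse also uses a reservoir of spins, while our main comparison uses an adjustable field and no blocks. All spins are left unconstrained, and the field is raised along a monotone coupling until the configuration has the required number of particles. This needs no estimate on correlations.

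The article leaves several questions open.
\begin{itemize}
\item Our exponents are far from optimal. What is the best comparison, and is there one for logarithmic Sobolev constants?
\item Corollary~\ref{c_threshold} shows that the two threshold problems of~\cite{KPPY} are the same problem. It does not locate the threshold.
\item What can be said about several conserved quantities, or about systems that are not attractive?
\end{itemize}

The article is organized as follows. Section~\ref{s_setting} contains the setting and the results, and Section~\ref{s_aux} some auxiliary lemmas. In Section~\ref{s_main} we reduce the comparison to three propositions, which are proved in Sections~\ref{s_reservoir}, \ref{s_forms} and~\ref{s_combine}. The converse is proved in Section~\ref{s_converse} and the corollaries in Section~\ref{s_cor}. The appendix states the published results that the corollaries use.

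\section*{Conventions and Notation}

\begin{itemize}
\item We write $x+i=x\cup\{i\}$, always with $i\notin x$. The configuration $x^i$ is $x$ with the state of site $i$ changed.
\item $\mu(f)$ is the expectation of $f$ under $\mu$. We write $\var$ for variance and $\sd$ for standard deviation.
\item A dot denotes the derivative in $\lambda$.
\item $\G_\Delta$ is the class of graphs with at least two vertices and maximum degree at most $\Delta$.
\item Constants $C$ and $c$ may change from line to line. They never depend on $N$ or $k$.
\end{itemize}

\section{Setting and main results}\label{s_setting}

Let $V$ be a partially ordered set with $N\ge2$ elements. The state space $\Omega$ consists of the downward closed subsets of $V$. It is closed under unions and intersections. For the trivial order, $\Omega=\{0,1\}^V$; other orders encode hard constraints. An \emph{edge} is a pair $e=(x,i)$ with $x,x+i\in\Omega$.

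Let $\mu$ be a strictly positive probability measure on $\Omega$, and put $\rho(x,i)=\mu(x+i)/\mu(x)$ for each edge. We make two assumptions.
\begin{itemize}
\item The system is attractive: if $i\ne j$ and $x,x+i,x+j\in\Omega$, then
\begin{equation}\label{e_attr}
\rho(x,i)\le\rho(x+j,i).
\end{equation}
\item The local fields are bounded: there is $K\ge1$ such that for every edge
\begin{equation}\label{e_K}
K^{-1}\le\rho(x,i)\le K .
\end{equation}
\end{itemize}
For example, let $G=(V,E)\in\G_\Delta$, and let $\sigma_i=\pm1$ according to whether $i\in x$ or not. The \emph{Ising model}
\[
\mu(x)=\frac1Z\exp\Big(\beta\sum_{ij\in E}\sigma_i\sigma_j+\sum_{i\in V}h_i\sigma_i\Big),\qquad\beta\ge0,
\]
satisfies both assumptions with $K=\exp(2\beta\Delta+2|h|_\infty)$.

\begin{definition}[Glauber dynamics]
Each site is resampled at rate one from its conditional law under $\mu_\lambda$. For an edge $e=(x,i)$ put
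\[
b_\lambda(e)=\frac{e^\lambda\rho(e)}{1+e^\lambda\rho(e)},\qquad c_\lambda(e)=\mu_\lambda(x)\,b_\lambda(e)=\mu_\lambda(x+i)\,(1-b_\lambda(e)).
\]
The relaxation time $\tau(\lambda)$ is the smallest constant such that, for all $f$,
\[
\var_{\mu_\lambda}(f)\le\tau(\lambda)\sum_{(x,i)}c_\lambda(x,i)\,\big(f(x+i)-f(x)\big)^2 .
\]
\end{definition}

\begin{definition}[Kawasaki dynamics]
Two configurations $y,y'\in\Omega$ with $k$ particles are adjacent if they differ at exactly two sites. The dynamics jumps from $y$ to each adjacent $y'$ at rate $\min\{1,\nu_k(y')/\nu_k(y)\}$. Its Dirichlet form is the sum over unordered adjacent pairs
\[
\D(f)=\sum_{\{y,y'\}}\min\{\nu_k(y),\nu_k(y')\}\,\big(f(y)-f(y')\big)^2 .
\]
The relaxation time $T(k)$ is the smallest constant such that $\var_{\nu_k}(f)\le T(k)\,\D(f)$ for all $f$.
\end{definition}

The main result is the following comparison.

\begin{theorem}\label{t_main}
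Assume \eqref{e_attr} and \eqref{e_K}. Let $\tau\ge1$ be such that $\tau(\lambda)\le\tau$ for all $\lambda\in\R$. Then for every $1\le k\le N-1$,
\[
T(k)\le160\,K^2N^3\tau^2\log(2NK\tau).
\]
\end{theorem}

It is enough to control the gce on an interval of fields across which the particle number passes $k$.

\begin{theorem}\label{t_local}
Assume \eqref{e_attr} and \eqref{e_K}. Let $I=[\lambda_-,\lambda_+]\subset[-\Lambda,\Lambda]$, and let $\tau\ge1$ be such that $\tau(\lambda)\le\tau$ on $I$. Put
\[
\ell=2+\log K+\Lambda,\qquad A=16\,K^2N^3\tau^2\ell .
\]
If $1\le k\le N-1$ and
\begin{equation}\label{e_window}
\max\big\{\mu_{\lambda_-}(S\ge k),\ \mu_{\lambda_+}(S\le k)\big\}\le\frac1{KNA},
\end{equation}
then $T(k)\le A$.
\end{theorem}

\begin{remark}[Mixing times and local moves]\label{r_mix}
We have $\min\nu_k\ge(2K)^{-N}$, so the total variation mixing time is at most $CN\log(2K)\,T(k)$; see \cite[Chapter~20]{LP}. If $\Omega=\{0,1\}^V$, one may also restrict the jumps to the edges of any connected graph on $V$. By Lemma~\ref{l_move} this costs at most a factor $K^4N^7$.
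\end{remark}

The converse says that the Kawasaki dynamics controls the Glauber dynamics once a reservoir has been attached to the system.

\begin{theorem}\label{t_converse}
Let $r$ be a strictly positive probability measure on $\{0,1\}^n$ and let $I\subset\R$ be compact. There is $C=C(r,I)$ with the following property. Let $\mu$ be a measure on $\{0,1\}^N$ satisfying \eqref{e_K}, let $\lambda\in I$ and let $M\ge CN^2$ be an integer. Let $T'$ be the Kawasaki relaxation time of $\mu\otimes r^{\otimes M}$ with $k=\lfloor M\,r_\lambda(S)\rfloor$ particles. Then the Glauber relaxation time of $\mu_\lambda$ satisfies
\[
\tau(\lambda)\le CK^2M\,T'.
\]
\end{theorem}

We turn to the applications. Fix $\Delta\ge3$ and $\beta>0$, and let $\mu$ be the Ising model with $h=0$. Let $m(\lambda)$ be the particle density of the plus state with field $\lambda$ on the $\Delta$-regular tree. We call the gce \emph{fast above $\lambda_0$} if, for each compact $I\subset(\lambda_0,\infty)$, there is $C$ such that $\tau(\lambda)\le N^C$ for all $G\in\G_\Delta$ and $\lambda\in I$. We call the ce \emph{fast above $m_0$} if, for each compact $J\subset(m_0,1)$, there is $C$ such that $T(k)\le N^C$ for all $G\in\G_\Delta$ and $k/N\in J$.

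\begin{corollary}[Equivalence of dynamical thresholds]\label{c_threshold}\leavevmode
\begin{enumerate}
\item Let $\mathcal C\subset\G_\Delta$ be closed under adding isolated vertices. Then $\max_kT(k)$ is bounded on $\mathcal C$ by a power of $N$ if and only if $\sup_\lambda\tau(\lambda)$ is.
\item Let $\lambda_0\ge0$. The gce is fast above $\lambda_0$ if and only if the ce is fast above $m(\lambda_0)$.
\end{enumerate}
\end{corollary}

The remaining corollaries are unconditional bounds. We know of no earlier polynomial bound for the critical cases of Corollary~\ref{c_critical}, nor for the dynamics in Corollaries~\ref{c_fk} and~\ref{c_part}.

\begin{corollary}[Critical Ising models]\label{c_critical}
Consider the Ising model with $|h|_\infty\le h_0$ in one of the following cases:
\begin{enumerate}
\item $G\in\G_\Delta$ and $\beta\le\beta_u$, where $\Delta\ge3$ and $(\Delta-1)\tanh\beta_u=1$;
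\item $G$ is a finite subgraph of $\mathbb Z^d$ with $d\ge5$, and $\beta\le\beta_c(d)$.
\end{enumerate}
Then for every $k$ the Kawasaki dynamics has mixing time at most $N^C$, where $C$ depends only on $h_0$ and on $\Delta$ or $d$. If $G$ is connected, the same holds with nearest-neighbor jumps.
\end{corollary}

Boundary conditions are bounded fields, so they are included.

\begin{corollary}[FK--Ising model with $k$ edges]\label{c_fk}
Let $G$ be any graph with $N\ge2$ edges. For a set $x$ of edges let $\kappa(x)$ be the number of components of the spanning subgraph, and let $\mu(x)\propto2^{\kappa(x)}$. Then $T(k)\le N^C$ for all $k$, with an absolute constant $C$. Consequently, the numbers $Z_k=\sum_{|x|=k}2^{\kappa(x)}$ admit a fully polynomial randomized approximation scheme.
\end{corollary}

For cluster weight $q\le1$ in place of $2$, the analogous statement comes from log-concavity~\cite{ALOV}.

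\begin{corollary}[Integer partitions]\label{c_part}
Consider the chain on Young diagrams with $k\ge2$ cells that performs each possible move of a single cell at rate one. Its relaxation time is $O(k^{10}\log k)$.
\end{corollary}

Bhakta, Cousins, Fahrbach \& Randall~\cite{BCFR} sample partitions, and other elements of fixed rank, by running the chain for the gce and rejecting samples of the wrong size. Here the size is preserved at every step.

Let us describe the proof of Theorem~\ref{t_local}. We couple the measures $\mu_\lambda$, $\lambda\in I$, by a process $Z_\lambda$ that adds one particle at a time. The last configuration with $k$ particles visited by this process has a law comparable to $\nu_k$. This takes the place of the equivalence of ensembles. The value of a function $f$ at that configuration is the sum, along the path of $Z$, of a one-form $\alpha$. The exterior derivative $d\alpha$ consists exactly of the Kawasaki gradients of $f$. Attractivity implies that a one-form with small exterior derivative is close to a gradient. The sum along the path then nearly telescopes, and so $f$ is nearly constant.

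Several ingredients have predecessors. The process $Z$ is a discrete version of Moser's flow~\cite{Mos}, and it is increasing because of Holley's coupling~\cite{Hol}. The observation that a mixing bound yields a lower bound on the probability of a given rank is due to~\cite{BCFR}. For continuous spins, the Laplacian on one-forms and its maximum principle were used by Helffer \& Sj\"ostrand~\cite{HS}. Bochner identities for jump processes appear in~\cite{BCDP}, and a Perron--Frobenius argument for the gradient of an eigenfunction appears in~\cite{Nac}.

\section{Auxiliary Lemmas}\label{s_aux}

We first fix the notation for forms. A \emph{one-form} is a real function on edges. A \emph{square} is a quadruple $x,x+i,x+j,x+i+j\in\Omega$, with an arbitrary but fixed order of $i$ and $j$. Its edges are
\[
e_1=(x,i),\qquad e_2=(x+i,j),\qquad e_3=(x,j),\qquad e_4=(x+j,i).
\]
For a function $g$ and a one-form $\alpha$ we set
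\[
dg(x,i)=g(x+i)-g(x),\qquad d\alpha=\alpha(e_1)+\alpha(e_2)-\alpha(e_3)-\alpha(e_4).
\]
Then $ddg=0$, and $dS=1$ on every edge. With $c_a=c_\lambda(e_a)$, the square is given the weight
\begin{equation}\label{e_omega}
\omega_\lambda=\min\Big\{\frac{c_1c_2}{\mu_\lambda(x+i)},\ \frac{c_3c_4}{\mu_\lambda(x+j)}\Big\}\le\min\{c_2,c_4\}.
\end{equation}
The symbols $\langle\cdot,\cdot\rangle_\lambda$ and $\|\cdot\|_\lambda$ refer to the weights $\mu_\lambda$ on configurations, $c_\lambda$ on edges and $\omega_\lambda$ on squares. The adjoint of $g\mapsto dg$ is
\begin{equation}\label{e_dstar}
d^*\alpha(x)=\frac1{\mu_\lambda(x)}\Big(\sum_{e\text{ ends at }x}c_\lambda(e)\alpha(e)-\sum_{e\text{ starts at }x}c_\lambda(e)\alpha(e)\Big).
\end{equation}
The Glauber dynamics has generator $-d^*d$, and $\var_{\mu_\lambda}(g)\le\tau(\lambda)\|dg\|_\lambda^2$.

\begin{lemma}\label{l_basic}
Put $\pi(\lambda)=\frac{e^\lambda}{1+e^\lambda}\,\mu_\lambda(S=k)$.
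\begin{enumerate}
\item For every edge $e=(y,i)$ with $|y|=k$, we have $K^{-1}\pi(\lambda)\nu_k(y)\le c_\lambda(e)\le K\pi(\lambda)\nu_k(y)$.
\item For every edge, $|\dot c_\lambda(e)|\le Nc_\lambda(e)$.
\item $\min\mu_\lambda\ge(2Ke^{|\lambda|})^{-N}$.
\item If $NKe^{-\Lambda}\le1$, then $\mu_{-\Lambda}(S\ge1)$ and $\mu_\Lambda(S\le N-1)$ are at most $2NKe^{-\Lambda}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\mu_\lambda(y)=\mu_\lambda(S=k)\nu_k(y)$, and the ratio of $b_\lambda(e)$ to $e^\lambda/(1+e^\lambda)$ lies between $1$ and $\rho(e)$. This gives (1). For (2), the logarithmic derivative of $c_\lambda(x,i)$ is $S(x)+1-b_\lambda(x,i)-\mu_\lambda(S)$, which lies in $[-N,N]$.

Any two configurations $x,y$ are joined, through $x\cap y$, by a path of $|x\triangle y|$ edges. Hence $\mu_\lambda(x)\le(Ke^{|\lambda|})^N\mu_\lambda(y)$, which gives (3). Similarly $\mu_{-\Lambda}(x)\le(Ke^{-\Lambda})^{|x|}$. Summing over $x\neq\emptyset$ gives $(1+Ke^{-\Lambda})^N-1\le2NKe^{-\Lambda}$. The other bound in (4) is symmetric.
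\end{proof}

\begin{lemma}\label{l_coupling}
Two copies of the Glauber dynamics started from $x\subset y$ can be coupled so that they use the same update times and stay ordered.
\end{lemma}

\begin{proof}
Let $p(x,i)$ be the probability that $i$ is occupied after an update at $i$. It suffices to show that $p(x,i)\le p(y,i)$, since we can then use the same uniform variable in both copies. Now $p(x,i)=0$ if a predecessor of $i$ is missing from $x$, and $p(x,i)=1$ if a successor of $i$ belongs to $x$. Otherwise $p(x,i)=b_\lambda(x\setminus\{i\},i)$. If $y$ is of the first type then so is $x$, and if $x$ is of the second type then so is $y$. It remains to treat the case in which both are of the third type. Then $y\setminus\{i\}$ is obtained from $x\setminus\{i\}$ by adding one element at a time within $\Omega$, and \eqref{e_attr} applies at each step.
\end{proof}

The next lemma is a crude form of the moving particle estimate of~\cite{LY93,Yau96}.

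\begin{lemma}\label{l_move}
Let $\Omega=\{0,1\}^V$ and let $H$ be a connected graph on $V$. Let $\D_H$ be the part of $\D$ that comes from jumps along edges of $H$. Then $\D\le K^4N^7\D_H$.
\end{lemma}

\begin{proof}
Let $y'$ arise from $y$ by moving a particle from $i$ to $j$. Fix a self-avoiding path from $i$ to $j$ in $H$. Let $z_0=i,z_1,\dots,z_s$ be its occupied sites in order, and put $z_{s+1}=j$. For $t=s,s-1,\dots,0$, move the particle at $z_t$ along the path to $z_{t+1}$. This leads from $y$ to $y'$ in fewer than $N$ nearest-neighbor jumps, none of them repeated.

Every intermediate configuration differs from $y$ in at most four sites, namely $z_t$, $z_{t+1}$, $j$ and the position of the moving particle. So its weight is at least $K^{-4}\nu_k(y)$. For the same reason, a given nearest-neighbor jump is used by at most $N^6$ triples $(y,i,j)$. The Cauchy--Schwarz inequality along each sequence of jumps gives the claim.
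\end{proof}

\begin{lemma}\label{l_flip}
Let $\Omega=\{0,1\}^V$ and put $F_\lambda(f)=\sum_{i}\sum_x\mu_\lambda(x)\big(f(x^i)-f(x)\big)^2$.
\begin{enumerate}
\item $F_\lambda(f)\le4Ke^{|\lambda|}\,\|df\|_\lambda^2$.
\item For the Ising model on $G\in\G_\Delta$, we have $\tau(\lambda)\le2$ whenever $e^{|\lambda|}\ge2\Delta K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $c_\lambda(x,i)=(\mu_\lambda(x)+\mu_\lambda(x+i))\,b_\lambda(1-b_\lambda)$ and that $b_\lambda(1-b_\lambda)\ge(4Ke^{|\lambda|})^{-1}$. For (2), either all $b_\lambda(e)$ or all $1-b_\lambda(e)$ are at most $1/(2\Delta)$. In the coupling of Lemma~\ref{l_coupling}, a single disagreement therefore disappears at rate one and spreads at total rate at most $1/2$. By path coupling the Hamming distance contracts at rate $1/2$. Such a contraction rate is a lower bound on the spectral gap \cite[Chapters~13 and~14]{LP}.
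\end{proof}

\section{Proof of Theorem~\ref{t_local} and Theorem~\ref{t_main}}\label{s_main}

In this section and the next three, $I$, $\tau$ and $\ell$ are as in Theorem~\ref{t_local}. The proof rests on three propositions. The first one constructs the process that turns the field into a reservoir.

\begin{proposition}\label{p_reservoir}
There is a process $(Z_\lambda)_{\lambda\in I}$ in $\Omega$, all of whose jumps are of the form $x\to x+i$, such that $Z_\lambda$ has law $\mu_\lambda$ for every $\lambda\in I$. Its jumps along an edge $e$ have mean intensity $c_\lambda(e)\,w_\lambda(e)\,d\lambda$, where
\[
1\le w_\lambda(e)\le\tfrac12N^2\tau\ell .
\]
\end{proposition}

The second one extends the Poincar\'e inequality of the gce from functions to one-forms, with the same constant.

\begin{proposition}\label{p_forms}
For every $\lambda$ and every one-form $\alpha$,
\[
\|\alpha\|_\lambda^2\le\tau(\lambda)\big(\|d^*\alpha\|_\lambda^2+\|d\alpha\|_\lambda^2\big).
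\]
\end{proposition}

The third one combines the first two.

\begin{proposition}\label{p_combine}
Let $\alpha$ be a one-form, and let $X$ be the sum of $\alpha(e)$ over the edges $e$ along which $Z$ jumps. Then
\[
\sd(X)\le\sqrt\tau\,\big(\|\alpha\|_{\lambda_-}+\|\alpha\|_{\lambda_+}\big)+2N^{3/2}\tau\sqrt\ell\,\Big(\int_I\|d\alpha\|_\lambda^2\,d\lambda\Big)^{1/2}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t_local}]
Let $f$ be a function on $\{S=k\}$ with $\nu_k(f)=0$, and put $s^2=\nu_k(f^2)$. Define
\[
\alpha(x,i)=\begin{cases}f(x)&\text{if }|x|=k,\\0&\text{otherwise,}\end{cases}\qquad\qquad\Pi=\int_I\pi(\lambda)\,d\lambda .
\]

\emph{Step 1: The norms of $\alpha$ and $d\alpha$.} At most $N$ edges start at any configuration. Lemma~\ref{l_basic}(1) therefore gives
\begin{equation}\label{e_alpha}
\|\alpha\|_\lambda^2\le KN\pi(\lambda)\,s^2 .
\end{equation}
Consider a square with lowest configuration $x$. If $|x|=k$, then $d\alpha=f(x)-f(x)=0$. If $|x|=k-1$, then $d\alpha=f(x+i)-f(x+j)$. In all other cases $\alpha$ vanishes on the square. Each adjacent pair $\{y,y'\}$ arises from exactly one square, the one with $x=y\cap y'$. By \eqref{e_omega} and Lemma~\ref{l_basic}(1),
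\begin{equation}\label{e_dalpha}
\|d\alpha\|_\lambda^2\le K\pi(\lambda)\,\D(f).
\end{equation}

\emph{Step 2: Comparison with the ce.} For $|y|=k$, let $B_y$ be the event that $Z$ makes a jump starting at $y$. Since $S(Z_\lambda)$ is increasing, these events are disjoint, and $X=f(y)$ on $B_y$. As $k<N$, at least one edge starts at $y$. Proposition~\ref{p_reservoir} and Lemma~\ref{l_basic}(1) yield
\begin{equation}\label{e_equiv}
K^{-1}\,\Pi\,\nu_k(y)\le\PP(B_y)\le\tfrac12KN^3\tau\ell\;\Pi\,\nu_k(y).
\end{equation}
The lower bound implies
\begin{equation}\label{e_lower}
\var(X)\ge\sum_y\PP(B_y)\big(f(y)-\E X\big)^2\ge K^{-1}\Pi\,s^2 .
\end{equation}

\emph{Step 3: The boundary terms.} The union of the events $B_y$ is $\{S(Z_{\lambda_-})\le k<S(Z_{\lambda_+})\}$. By \eqref{e_window} it has probability at least $1/2$. The upper bound in \eqref{e_equiv} then gives $\Pi\ge(KN^3\tau\ell)^{-1}$. Using \eqref{e_window} once more,
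\[
\pi(\lambda_\pm)\le\frac1{16K^3N^4\tau^2\ell}\le\frac{\Pi}{16K^2N\tau}.
\]
By \eqref{e_alpha}, each of the two terms $\sqrt\tau\,\|\alpha\|_{\lambda_\pm}$ is at most $\frac14\sqrt{\Pi/K}\,s$.

\emph{Step 4: Conclusion.} We insert \eqref{e_dalpha}, \eqref{e_lower} and Step~3 into Proposition~\ref{p_combine} and get
\[
\sqrt{\Pi/K}\;s\le\tfrac12\sqrt{\Pi/K}\;s+2N^{3/2}\tau\sqrt\ell\,\sqrt{K\Pi\,\D(f)}.
\]
The factor $\Pi>0$ cancels, and $s^2\le16K^2N^3\tau^2\ell\,\D(f)=A\,\D(f)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_main}]
Put $R=2NK\tau\ge4$. We apply Theorem~\ref{t_local} with $\Lambda=7\log R$ and $I=[-\Lambda,\Lambda]$, so that $\ell\le10\log R$. By Lemma~\ref{l_basic}(4), the left-hand side of \eqref{e_window} is at most $2NKR^{-7}$. Moreover,
\[
2NKR^{-7}\cdot KNA=32K^4N^5\tau^2\ell\,R^{-7}\le10R^{-2}\log R\le1 .
\]
Thus \eqref{e_window} holds, and $T(k)\le A\le160K^2N^3\tau^2\log R$.
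\end{proof}

\section{Proof of Proposition~\ref{p_reservoir}}\label{s_reservoir}

Fix $\lambda\in I$ and let $P_t$ be the Glauber semigroup of $\mu_\lambda$. Put
\[
u_\lambda=\int_0^\infty\big(P_tS-\mu_\lambda(S)\big)\,dt,\qquad w_\lambda=du_\lambda=\int_0^\infty dP_tS\,dt .
\]
Then $u_\lambda$ is the unique centered solution of $d^*du_\lambda=S-\mu_\lambda(S)$. In particular, $w_\lambda$ depends continuously on $\lambda$.

We begin with the lower bound on $w_\lambda$. Couple two copies of the dynamics started from $x$ and $x+i$ as in Lemma~\ref{l_coupling}. They stay ordered, and they differ at $i$ until that site is first updated. Hence $dP_tS(x,i)\ge e^{-t}$, and $w_\lambda\ge1$.

For the upper bound, $\var_{\mu_\lambda}(S)\le N^2/4$ and the spectral gap give
\[
|P_tS(x)-\mu_\lambda(S)|\le\tfrac N2\,\mu_\lambda(x)^{-1/2}e^{-t/\tau}.
\]
Therefore $dP_tS\le N\min\{1,(\min\mu_\lambda)^{-1/2}e^{-t/\tau}\}$. We integrate in $t$ and use Lemma~\ref{l_basic}(3) and $N\ge2$:
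\[
w_\lambda\le N\tau\Big(1+\frac N2\log(2Ke^\Lambda)\Big)\le\tfrac12N^2\tau\ell .
\]

Now let $Z$ be the inhomogeneous Markov chain, with $\lambda$ as its time parameter, that starts from $\mu_{\lambda_-}$ and jumps from $x$ to $x+i$ at rate $b_\lambda(x,i)\,w_\lambda(x,i)$. For every function $g$,
\[
\frac d{d\lambda}\mu_\lambda(g)=\langle g,S-\mu_\lambda(S)\rangle_\lambda=\langle dg,w_\lambda\rangle_\lambda=\sum_{(x,i)}\mu_\lambda(x)\,b_\lambda(x,i)\,w_\lambda(x,i)\,\big(g(x+i)-g(x)\big).
\]
So $\mu_\lambda$ solves the forward equation of $Z$. This is a finite linear system with continuous coefficients, and by uniqueness $Z_\lambda$ has law $\mu_\lambda$. The mean intensity of jumps along $(x,i)$ is then $\mu_\lambda(x)\,b_\lambda w_\lambda=c_\lambda w_\lambda$. \qed

\section{Proof of Proposition~\ref{p_forms}}\label{s_forms}

We drop the index $\lambda$ and write $Q(\alpha)=\|d^*\alpha\|^2+\|d\alpha\|^2$. The weights \eqref{e_omega} were chosen so that the following lemma holds. This is the only place in this section where attractivity is used.

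\begin{lemma}\label{l_sign}
For every one-form $\alpha$ we have $Q(|\alpha|)\le Q(\alpha)$.
\end{lemma}

\begin{proof}
Write $Q(\alpha)=\sum_{e,e'}q(e,e')\,\alpha(e)\alpha(e')$ with $q$ symmetric. It suffices to show that $q(e,e')\le0$ for $e\ne e'$.

By \eqref{e_dstar}, two edges with a common endpoint $z$ receive the contribution $\pm c(e)c(e')/\mu(z)$ from $\|d^*\alpha\|^2$. The sign is positive if both start at $z$ or both end at $z$. In these two cases the edges lie in a common square, because $\Omega$ is closed under unions and intersections. Hence $q(e,e')\le0$ if $e$ and $e'$ lie in no common square.

Two distinct edges lie in at most one common square. For the edges of a square we find
\begin{align*}
q(e_1,e_3)&=\frac{c_1c_3}{\mu(x)}-\omega,& q(e_2,e_4)&=\frac{c_2c_4}{\mu(x+i+j)}-\omega,\\
q(e_1,e_2)&=\omega-\frac{c_1c_2}{\mu(x+i)},& q(e_3,e_4)&=\omega-\frac{c_3c_4}{\mu(x+j)},
\end{align*}
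and $q(e_1,e_4)=q(e_2,e_3)=-\omega$. The entries in the second row are nonpositive by the definition of $\omega$.

For the first row, write $b_a=b(e_a)$. By \eqref{e_attr} we have $b_1\le b_4$ and $b_3\le b_2$. Therefore
\begin{align*}
\frac{c_1c_3}{\mu(x)}&=c_1b_3\le c_1b_2=\frac{c_1c_2}{\mu(x+i)},\\
\frac{c_2c_4}{\mu(x+i+j)}&=c_2(1-b_4)\le c_2(1-b_1)=\frac{c_1c_2}{\mu(x+i)}.
\end{align*}
Exchanging $i$ and $j$ shows that both left-hand sides are also at most $c_3c_4/\mu(x+j)$. So both are at most $\omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p_forms}]
Let $\theta$ be the minimum of $Q(\alpha)$ over $\|\alpha\|=1$. By Lemma~\ref{l_sign} there is a minimizer $a\ge0$. We test its Euler--Lagrange equation with $dg$ for an arbitrary function $g$. Since $ddg=0$, this gives
\[
\langle d^*a,d^*dg\rangle=\theta\langle a,dg\rangle=\theta\langle d^*a,g\rangle .
\]
Thus $\varphi=d^*a$ satisfies $d^*d\varphi=\theta\varphi$. It is centered, because $\langle\varphi,1\rangle=\langle a,d1\rangle=0$. It is not zero, because
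\[
\langle\varphi,S\rangle=\langle a,dS\rangle=\sum_ec(e)a(e)>0 .
\]
The Poincar\'e inequality applied to $\varphi$ gives $\theta\ge1/\tau(\lambda)$.
\end{proof}

\section{Proof of Proposition~\ref{p_combine}}\label{s_combine}

For $\lambda\in I$, let $g_\lambda$ be the minimizer of $\|\alpha-dg\|_\lambda$ among functions with $g(\emptyset)=0$. It solves a nondegenerate linear system with smooth coefficients, so it is smooth in $\lambda$. Put $\zeta_\lambda=\alpha-dg_\lambda$.

\begin{lemma}\label{l_proj}
For $\lambda\in I$,
\[
\var_{\mu_\lambda}(g_\lambda)\le\tau\|\alpha\|_\lambda^2,\qquad\|\zeta_\lambda\|_\lambda^2\le\tau\|d\alpha\|_\lambda^2,\qquad\var_{\mu_\lambda}(\dot g_\lambda)\le N^2\tau^2\|d\alpha\|_\lambda^2 .
\]
\end{lemma}

\begin{proof}
The form $dg_\lambda$ is an orthogonal projection of $\alpha$, so $\|dg_\lambda\|_\lambda\le\|\alpha\|_\lambda$. The Poincar\'e inequality gives the first bound. Next, $d^*\zeta_\lambda=0$ and $d\zeta_\lambda=d\alpha$, so the second bound is Proposition~\ref{p_forms}.

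For every fixed function $\varphi$ we have $\sum_ec_\lambda(e)\,\zeta_\lambda(e)\,d\varphi(e)=0$. Differentiating in $\lambda$ yields
\[
\langle d\dot g_\lambda,d\varphi\rangle_\lambda=\sum_e\dot c_\lambda(e)\,\zeta_\lambda(e)\,d\varphi(e).
\]
We choose $\varphi=\dot g_\lambda$. Lemma~\ref{l_basic}(2) and the Cauchy--Schwarz inequality give $\|d\dot g_\lambda\|_\lambda\le N\|\zeta_\lambda\|_\lambda$. The third bound follows from the Poincar\'e inequality and the second bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p_combine}]
At a jump of $Z$ along $e$ at time $\lambda$, we split $\alpha(e)=dg_\lambda(e)+\zeta_\lambda(e)$. The first summand is the jump of $\lambda\mapsto g_\lambda(Z_\lambda)$. Hence
\[
X=g_{\lambda_+}(Z_{\lambda_+})-g_{\lambda_-}(Z_{\lambda_-})-\int_I\dot g_\lambda(Z_\lambda)\,d\lambda+\sum_{\text{jumps }(\lambda,e)}\zeta_\lambda(e).
\]
We estimate the standard deviation of each term, using that $Z_\lambda$ has law $\mu_\lambda$. Write $J^2=\int_I\|d\alpha\|_\lambda^2\,d\lambda$.

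By Lemma~\ref{l_proj}, the first two terms contribute at most $\sqrt\tau\,\|\alpha\|_{\lambda_\pm}$.

For the integral we use Minkowski's inequality, Lemma~\ref{l_proj} and $|I|\le2\ell$:
\[
\sd\Big(\int_I\dot g_\lambda(Z_\lambda)\,d\lambda\Big)\le N\tau\int_I\|d\alpha\|_\lambda\,d\lambda\le N\tau\sqrt{2\ell}\;J .
\]

Finally, $Z$ makes at most $N$ jumps. By Proposition~\ref{p_reservoir} and Lemma~\ref{l_proj},
\[
\E\Big(\sum_{\text{jumps}}\zeta_\lambda(e)\Big)^2\le N\int_I\sum_ec_\lambda(e)\,w_\lambda(e)\,\zeta_\lambda(e)^2\,d\lambda\le\tfrac12N^3\tau^2\ell\,J^2 .
\]
Since $N\sqrt2+N^{3/2}/\sqrt2\le2N^{3/2}$ for $N\ge2$, the proposition follows.
\end{proof}

\section{Proof of Theorem~\ref{t_converse}}\label{s_converse}

Let $\nu$ be the ce of $\mu\otimes r^{\otimes M}$ with $k$ particles, and let $\bar\nu$ be its marginal on the first $N$ sites. The ce does not change under tilting, so
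\[
\bar\nu(x)\propto\mu_\lambda(x)\,\PP\big(\Sigma=k-S(x)\big),
\]
where $\Sigma$ is a sum of $M$ independent copies of $S$ under $r_\lambda$. Each copy takes every value in $\{0,\dots,n\}$ with a probability that is bounded below uniformly in $\lambda\in I$. The local limit theorem \cite[Chapter~VII]{Pet} therefore holds uniformly in $\lambda\in I$. All values $k-S(x)$ lie within $N+1$ of $\E\Sigma$. If $M\ge CN^2$ with $C$ large, their probabilities agree up to a factor $2$. Hence
\[
\tfrac12\mu_\lambda\le\bar\nu\le2\mu_\lambda .
\]

Let $f$ depend only on the first $N$ sites. Then $\var_{\mu_\lambda}(f)\le2\var_\nu(f)\le2T'\D(f)$. To estimate $\D(f)$, bound the minimum of two weights by their mean, and put $K'=Ke^{|\lambda|}$. A jump between one of the first $N$ sites and the reservoir acts on $f$ as a single flip. Such jumps contribute at most $nM\,F_\lambda(f)$. A jump between two of the first $N$ sites is a composition of two flips. Since $\mu_\lambda(x)\le K'\mu_\lambda(x^i)$, such jumps contribute at most $2N(1+K')F_\lambda(f)$. By Lemma~\ref{l_flip}(1),
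\[
\D(f)\le4K'\big(nM+4NK'\big)\|df\|_\lambda^2\le CK^2M\,\|df\|_\lambda^2 .
\]
This proves the theorem. \qed

\section{Proof of the corollaries}\label{s_cor}

\begin{proof}[Proof of Corollary~\ref{c_threshold}]
(1) The ``if'' part is Theorem~\ref{t_main}. For the ``only if'' part, Lemma~\ref{l_flip}(2) covers the fields with $e^{|\lambda|}\ge2\Delta K$. The remaining fields lie in a compact interval. There we apply Theorem~\ref{t_converse} with $r$ the uniform measure on one site and $M=\lceil CN^2\rceil$.

(2) Suppose that the gce is fast above $\lambda_0$, and let $J\subset(m(\lambda_0),1)$ be compact. By right-continuity there are $\lambda'>\lambda_->\lambda_0$ with $m(\lambda')<\min J$. Let $k/N\in J$. By Theorem~\ref{a_tree}, $\mu_\lambda(S)\le k-cN$ on $[\lambda_-,\lambda']$. Markov's inequality gives
\[
\mu_{\lambda_-}(S\ge k)\le\mu_{\lambda_-}\big(e^{(\lambda'-\lambda_-)(S-k)}\big)=\exp\int_{\lambda_-}^{\lambda'}\big(\mu_\lambda(S)-k\big)\,d\lambda\le e^{-cN}.
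\]
Since $\mu_\lambda(S)\ge Ne^\lambda/(K+e^\lambda)$, the same argument gives $\mu_{\lambda_+}(S\le k)\le e^{-cN}$ for a large fixed $\lambda_+$. On $[\lambda_-,\lambda_+]$ we have $\tau(\lambda)\le N^C$. Thus \eqref{e_window} holds for all large $N$, and Theorem~\ref{t_local} gives a polynomial bound on $T(k)$. The finitely many remaining graphs only affect the exponent.

Conversely, suppose that the ce is fast above $m(\lambda_0)$, and let $I\subset(\lambda_0,\infty)$ be compact. By Theorem~\ref{a_tree} there is a graph $H\in\G_\Delta$ whose mean density at the field $\min I$ exceeds $m(\lambda_0)$. The mean density increases with the field. So the mean densities of $H$ for $\lambda\in I$ lie in a compact subset of $(m(\lambda_0),1)$.

Let $r$ be the Ising measure of $H$. For $G\in\G_\Delta$, the measure $\mu\otimes r^{\otimes M}$ is the Ising measure of the disjoint union of $G$ and $M$ copies of $H$. Take $M=\lceil CN^2\rceil$ and $k=\lfloor M\,r_\lambda(S)\rfloor$. The density of $k$ particles in this union is within $O(1/C)$ of the mean density of $H$. For large $C$ it lies in a fixed compact subset of $(m(\lambda_0),1)$. Hence $T'$ is polynomial in $N$, and by Theorem~\ref{t_converse} so is $\tau(\lambda)$.
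\end{proof}

\begin{proof}[Proof of Corollary~\ref{c_critical}]
In case (2) put $\Delta=2d$. Let $\beta_*$ denote $\beta_u$ or $\beta_c(d)$, according to the case. Theorem~\ref{a_chi} and the trivial bound $\chi\le N$ give
\[
\int_0^\beta\chi(s)\,ds\le\int_0^{\beta_*}\min\Big\{N,\frac{C}{\beta_*-s}\Big\}\,ds\le C\log N .
\]
So the constant $\Gamma$ of Theorem~\ref{a_bd} is at most $N^C$. Tilting by $\lambda$ only adds $\lambda/2$ to the field $h$. By Lemma~\ref{l_flip}(1), $\tau(\lambda)\le2Ke^{|\lambda|}\Gamma$. Together with Lemma~\ref{l_flip}(2), this gives
\[
\sup_\lambda\tau(\lambda)\le\max\{2,\,4\Delta K^2\Gamma\}.
\]
Theorem~\ref{t_main} and Remark~\ref{r_mix} finish the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c_fk}]
Here the sites are the edges of $G$. The ratio $\rho(x,i)$ equals $1$ if the endpoints of $i$ are connected in $x$, and $1/2$ otherwise. So \eqref{e_attr} holds, and \eqref{e_K} holds with $K=2$. The gce $\mu_\lambda$ is the random-cluster measure with $q=2$ and $p/(1-p)=e^\lambda$. Since $c_\lambda(x,i)\ge\frac12\min\{\mu_\lambda(x),\mu_\lambda(x+i)\}$, Theorem~\ref{a_gj} gives $\sup_\lambda\tau(\lambda)\le N^C$. Theorem~\ref{t_main} then bounds $T(k)$.

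By Remark~\ref{r_mix}, each $\nu_k$ can be sampled approximately in polynomial time. The number $Z_0$ is explicit, and
\[
\frac{Z_{k+1}}{Z_k}=\frac1{k+1}\sum_x\nu_k(x)\sum_{i\notin x}\rho(x,i).
\]
The inner sum lies between $(N-k)/2$ and $N-k$. Each ratio can therefore be estimated with relative error $\varepsilon/(2N)$ from polynomially many samples. Multiplying the estimates gives the approximation scheme.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c_part}]
Let $V=\{1,\dots,k\}^2$ with the product order, and let $\mu$ be uniform on $\Omega$. Then $N=k^2$, $K=1$, and $\nu_k$ is the uniform measure on all partitions of $k$. Encode a diagram by its boundary path. The Glauber dynamics becomes the exclusion process on $2k$ sites with jump rates $p=e^\lambda/(1+e^\lambda)$ and $1-p$. By Theorem~\ref{a_asep},
\[
\tau(\lambda)\le\big(1-\cos(\pi/2k)\big)^{-1}\le2k^2 .
\]
Theorem~\ref{t_main} gives the claim.
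\end{proof}

\appendix
\section{Known results for the grand canonical ensemble}

These results are used only in Section~\ref{s_cor}. For the Ising model on a graph $G$, let $\chi(s)=\max_i\sum_j\langle\sigma_i\sigma_j\rangle_s$ be the susceptibility at inverse temperature $s$ and zero field.

\begin{theorem}[{Bauerschmidt \& Dagallier \cite[Theorem~1.1]{BD}}]\label{a_bd}
For $G\in\G_\Delta$, $\beta\ge0$ and every $h\in\R^V$, the Ising measure satisfies
\[
\var_\mu(f)\le\frac\Gamma2\sum_i\sum_x\mu(x)\big(f(x^i)-f(x)\big)^2,
\]
where
\[
\Gamma=\frac12+(2\Delta+1)\beta\,\exp\Big(2(2\Delta+1)\int_0^\beta\chi(s)\,ds\Big).
\]
\end{theorem}

This is the linearization of their logarithmic Sobolev inequality. We take the coupling matrix $((\Delta+1)\mathrm{Id}-\mathrm{Adj})/(2\Delta+1)$ and the inverse temperature $(2\Delta+1)\beta$. Their proof relies on the correlation inequality of Ding, Song \& Sun~\cite{DSS}.

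\begin{theorem}[Fisher~\cite{Fis}, Aizenman~\cite{Aiz}]\label{a_chi}
For $G\in\G_\Delta$ with $\Delta\ge3$ and $s<\beta_u$, we have $\chi(s)\le C(\Delta)/(\beta_u-s)$. For finite subgraphs of $\mathbb Z^d$ with $d\ge5$ and $s<\beta_c(d)$, we have $\chi(s)\le C(d)/(\beta_c(d)-s)$.
\end{theorem}

The first statement follows by summing Fisher's bound of $\langle\sigma_i\sigma_j\rangle_s$ by self-avoiding walks with weight $\tanh s$ per step. The second is the mean-field bound in infinite volume, combined with Griffiths' inequality.

\begin{theorem}[Carlson, Davies, Kolla \& Perkins~\cite{CDKP}; Dembo \& Montanari~\cite{DM}]\label{a_tree}
For the Ising model with $h=0$ and every $\lambda>0$, we have $\sup_{G\in\G_\Delta}\mu_\lambda(S)/N=m(\lambda)$.
\end{theorem}

The upper bound is proved in~\cite{CDKP}. By~\cite{DM}, regular graphs of large girth approach it. We also use the standard fact that $m$ is right-continuous and strictly increasing on $[0,\infty)$.

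\begin{theorem}[Guo \& Jerrum~\cite{GJ}]\label{a_gj}
For the random-cluster model with $q=2$ on any graph, the relaxation time of the lazy single-edge Metropolis chain is bounded by a fixed polynomial in the numbers of vertices and edges, uniformly in $p\in(0,1)$.
\end{theorem}

\begin{theorem}[See Labb\'e \& Lacoin~\cite{LL}]\label{a_asep}
The exclusion process on a segment of $n$ sites, with jump rates $p$ and $1-p$ and with between $1$ and $n-1$ particles, has spectral gap $1-2\sqrt{p(1-p)}\cos(\pi/n)$.
\end{theorem}

\begin{thebibliography}{GOVW09}

\bibitem[Aiz82]{Aiz}
M.~Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. \emph{Comm. Math. Phys.} 86:1--48, 1982.

\bibitem[ALOV19]{ALOV}
N.~Anari, K.~Liu, S.~Oveis Gharan and C.~Vinzant. Log-concave polynomials II: high-dimensional walks and an FPRAS for counting bases of a matroid. In \emph{STOC}, 2019.

\bibitem[BBD23]{BBD}
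R.~Bauerschmidt, T.~Bodineau and B.~Dagallier. Kawasaki dynamics beyond the uniqueness threshold. Preprint, 2023.

\bibitem[BCDP06]{BCDP}
A.-S.~Boudou, P.~Caputo, P.~Dai Pra and G.~Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. \emph{J. Funct. Anal.} 232:222--258, 2006.

\bibitem[BCFR17]{BCFR}
P.~Bhakta, B.~Cousins, M.~Fahrbach and D.~Randall. Approximately sampling elements with fixed rank in graded posets. In \emph{SODA}, 2017.

\bibitem[BD24]{BD}
R.~Bauerschmidt and B.~Dagallier. Log-Sobolev inequality for near critical Ising models. \emph{Comm. Pure Appl. Math.} 77, 2024. arXiv:2202.02301.

\bibitem[CCYZ25]{CCYZ}
X.~Chen, Z.~Chen, Y.~Yin and X.~Zhang. Rapid mixing at the uniqueness threshold. In \emph{STOC}, 2025.

\bibitem[CDKP22]{CDKP}
C.~Carlson, E.~Davies, A.~Kolla and W.~Perkins. Computational thresholds for the fixed-magnetization Ising model. In \emph{STOC}, 2022.

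\bibitem[CM00]{CM00}
N.~Cancrini and F.~Martinelli. On the spectral gap of Kawasaki dynamics under a mixing condition revisited. \emph{J. Math. Phys.} 41:1391--1423, 2000.

\bibitem[CMR02]{CMR02}
N.~Cancrini, F.~Martinelli and C.~Roberto. The logarithmic Sobolev constant of Kawasaki dynamics under a mixing condition revisited. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 38:385--436, 2002.

\bibitem[DM10]{DM}
A.~Dembo and A.~Montanari. Ising models on locally tree-like graphs. \emph{Ann. Appl. Probab.} 20:565--592, 2010.

\bibitem[DSS23]{DSS}
J.~Ding, J.~Song and R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186:477--492, 2023.

\bibitem[Fis67]{Fis}
M.~E.~Fisher. Critical temperatures of anisotropic Ising lattices. II. General upper bounds. \emph{Phys. Rev.} 162:480--485, 1967.

\bibitem[GJ18]{GJ}
H.~Guo and M.~Jerrum. Random cluster dynamics for the Ising model is rapidly mixing. \emph{Ann. Appl. Probab.} 28:1292--1313, 2018.

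\bibitem[GOVW09]{GOVW}
N.~Grunewald, F.~Otto, C.~Villani and M.~G.~Westdickenberg. A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 45:302--351, 2009.

\bibitem[Hol74]{Hol}
R.~Holley. Remarks on the FKG inequalities. \emph{Comm. Math. Phys.} 36:227--231, 1974.

\bibitem[HS94]{HS}
B.~Helffer and J.~Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.} 74:349--409, 1994.

\bibitem[JMPV23]{JMPV}
V.~Jain, M.~Michelen, H.~T.~Pham and T.-D.~Vuong. Optimal mixing of the down-up walk on independent sets of a given size. In \emph{FOCS}, 2023.

\bibitem[KM18]{KM}
Y.~Kwon and G.~Menz. Uniform LSI for the canonical ensemble on the 1d-lattice with strong, finite-range interaction. arXiv preprint, July 2018.

\bibitem[KPPY24]{KPPY}
A.~Kuchukova, M.~Pappik, W.~Perkins and C.~Yap. Fast and slow mixing of the Kawasaki dynamics on bounded-degree graphs. arXiv:2405.06209.

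\bibitem[LL19]{LL}
C.~Labb\'e and H.~Lacoin. Cutoff phenomenon for the asymmetric simple exclusion process and the biased card shuffling. \emph{Ann. Probab.} 47:1541--1586, 2019.

\bibitem[LP17]{LP}
D.~A.~Levin and Y.~Peres. \emph{Markov Chains and Mixing Times}. Second edition, American Mathematical Society, 2017.

\bibitem[LY93]{LY93}
S.~L.~Lu and H.-T.~Yau. Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. \emph{Comm. Math. Phys.} 156:399--433, 1993.

\bibitem[Mos65]{Mos}
J.~Moser. On the volume elements on a manifold. \emph{Trans. Amer. Math. Soc.} 120:286--294, 1965.

\bibitem[Nac03]{Nac}
\c{S}.~Nacu. Glauber dynamics on the cycle is monotone. \emph{Probab. Theory Related Fields} 127:177--185, 2003.

\bibitem[Pet75]{Pet}
V.~V.~Petrov. \emph{Sums of Independent Random Variables}. Springer, 1975.

\bibitem[Yau96]{Yau96}
H.-T.~Yau. Logarithmic Sobolev inequality for lattice gases with mixing conditions. \emph{Comm. Math. Phys.} 181:367--408, 1996.

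\end{thebibliography}

\end{document}
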